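\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,fullpage,enumerate,hyperref}

\newcommand{\ms}{\mathscr}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\td}{\operatorname{tr.deg.}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}

\title{Forms over two-dimensional henselian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{Mathematics Subject Classification} (2020): 11E76, 14G05, 14M22 (primary); 12J10, 12D15, 13J15 (secondary).}

\begin{document}

\begin{abstract}
We show that $k((x,y))$ is a $C_{i+2}$ field for every $C_i$ field $k$ of characteristic zero, and that the nonreal finite extensions of $\mathbb R((x,y))$ are $C_2$. This carries Greenberg's theorem on $k((x))$ over to power series in two variables.
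\end{abstract}

\maketitle

\section{Introduction}

A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero. Adjoining a variable is expected to raise $i$ by one. If $k$ is $C_i$, then $k(x)$ is $C_{i+1}$ by the work of Tsen, Lang \cite{Lan52} and Nagata \cite{Nag}, and $k((x))$ is $C_{i+1}$ by a theorem of Greenberg \cite{Gre}. Iteration takes care of $k(x,y)$ and $k((x))((y))$, but it does not reach the fraction field $k((x,y))$ of $k[[x,y]]$. Whether that field is $C_{i+2}$ is an old question, and we know of no answer in the literature even for $k=\mathbb C$.

Earlier results concern special forms. Diagonal forms over $\mathbb C((x,y))$ were treated in \cite{CDLR} by Weierstrass preparation. For quadratic forms over the fraction field of a two-dimensional henselian domain, the expected bound was obtained in \cite{COP} for separably closed residue fields, in \cite{Hu} for finite ones, and in \cite{HHK13} for more general ones. See also \cite{Izq} for a partial result on the Kato--Kuzumaki variants of the $C_i$ property over $\mathbb C((x,y))$.

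In Theorem~\ref{main} and Corollary~\ref{henselian} we answer the question for all fields $k$ of characteristic zero: if an excellent henselian local domain of dimension two has residue field $k$, and $k$ is $C_i$, then its fraction field is $C_{i+2}$. The forms may be singular, and nothing further is assumed about $k$.

There is a parallel question over the reals. Lang \cite{Lan53} conjectured that a nonreal function field in $n$ variables over $\mathbb R$ is $C_n$, and Beraldo \cite{Ber} has recently proved this. Using his main lemma, we show in Theorem~\ref{main} that the local analog holds in dimension two.

Both statements come from a transfer principle, Theorem~\ref{transfer}. It says that a projective family with sections of linearly bounded degree over all curves over $k((x))$ has points over $k((x,y))$. As in Greenberg's proof, we replace the coefficients by nearby polynomials and solve the new equations. In two variables, however, the resulting solutions can have base points of unbounded multiplicity, so one cannot pass to a limit. We show instead that they can be chosen on rationally connected subvarieties taken from a bounded family (Propositions~\ref{bounded} and~\ref{RC}). We then use the rational curves in these subvarieties to turn an approximate solution into an exact one (Theorem~\ref{lifting}).

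The first of these steps follows \cite{GHMS} in using reducible curves with cycles to detect rationally connected subvarieties; compare also \cite{Kol07} and \cite{HX}. The second combines field patching (\cite{HH}, \cite{HHK09}) with Koll\'ar's smoothing of combs over large fields (\cite{Kol99}, \cite{Kol04}). The two are linked by weak toroidalization, used as in Denef's proof of the Ax--Kochen theorem \cite{Den}.

Here is an outline. Section~\ref{setup} defines linearly solvable families and gives the two examples that we need. Section~\ref{patching} is about patching points on rationally connected varieties. Section~\ref{subfamilies}, which is independent of it, constructs the rationally connected subvarieties. The main results are proved in Section~\ref{results}.

\section{Definitions and Examples} \label{setup}

\subsection{Conventions}
Throughout, $k$ is a field of characteristic zero, and
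\[F=k((x)),\qquad R=k[[x,y]],\qquad \mm=(x,y),\qquad K=k((x,y)).\]
We use two consequences of Greenberg's approximation theorem \cite{Gre}. Among the systems of forms over $F$ of given degrees in a given number of variables, those with a nontrivial zero form an $x$-adically closed set. And every $F$-point of a $k$-variety is a limit of $F$-points that are algebraic over $k(x)$.

A field $L$ is {\em large} if every $L$-variety with an $L((\epsilon))$-point has an $L$-point. The $L$-points of a smooth connected $L$-variety are then Zariski dense if there are any. The fraction field of a domain that is complete with respect to a nonzero ideal is large \cite[Theorem~1.1]{Pop}.

Rational connectedness is always meant geometrically. A curve $\gamma:\PP^1\to Y$ on a smooth variety is {\em very free} if $H^1(\gamma^*T_Y(-2))=0$, and it {\em joins} $\gamma(0)$ to $\gamma(\infty)$. Any two geometric points of a smooth projective rationally connected variety are joined by a very free curve \cite[IV.3.9]{Kol96}.

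We say that a field {\em satisfies} $C(d,a)$ if, for every $\nu$, any $\nu$ forms of degree $d$ in more than $a\nu$ variables have a nontrivial common zero. A $C_i$ field satisfies $C(d,d^i)$ \cite{Nag}, and a real closed field satisfies $C(d,1)$ for odd $d$ \cite{Lan53}. If $k$ satisfies $C(d,a)$, then $k(x)$ satisfies $C(d,ad)$ by Tsen's count of coefficients, and hence so does $F$ by Greenberg's theorem.

\subsection{Linearly solvable families}
Let $W=\PP^r_k$, with $r\ge2$ and with affine coordinates $w=(w_1,\dots,w_r)$. A {\em test curve} over a field $E\supseteq k$ is a smooth projective geometrically connected $E$-curve $C$ having an $E$-point, together with a nonconstant morphism $\sigma:C\to W_E$ such that $H^1(C,\sigma^*\ms O(1))=0$. Its genus is less than $\deg\sigma$, and so
\begin{equation}\label{RR}
(j-1)\deg\sigma\ \le\ h^0(C,\sigma^*\ms O(j))\ \le\ (j+1)\deg\sigma\qquad(j\ge1).
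\end{equation}
Let $X$ be a projective $k$-scheme with a morphism to $W$ and a fixed projective embedding. A {\em lift} of $\sigma$ is a morphism $t:C\to X_E$ over $\sigma$, and its {\em ratio} is $\deg t/\deg\sigma$. We call $X$ {\em linearly solvable} if there is a $\lambda$ such that every test curve over $F$ has a lift of ratio at most $\lambda$.

Let $\ms O$ be a domain that is free over $k[w]$ with basis $e_1,\dots,e_m$, and let $f=(f_1,\dots,f_\nu)$ be forms of degree $d$ over $\ms O$ in variables $T_1,\dots,T_M$. Substituting $T_l=\sum_iT_{li}e_i$ gives $m\nu$ forms over $k[w]$ in $mM$ variables. After homogenizing in $w$ to a common degree $e$, they define a closed subscheme $X(f)\subseteq W\times\PP^{mM-1}$.

\begin{example}\label{tsen}
If $k$ satisfies $C(d,a)$ and $M>ad^2\nu$, then $X(f)$ is linearly solvable. Indeed, look for a solution in $H^0(C,\sigma^*\ms O(j))^{mM}$. By (\ref{RR}), this is a system of at most $m\nu(dj+e+1)\deg\sigma$ forms of degree $d$ over $F$ in at least $mM(j-1)\deg\sigma$ variables. Since $F$ satisfies $C(d,ad)$, it has a nontrivial zero for a value of $j$ that does not depend on the test curve.
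\end{example}

The second example rests on \cite[Lemma~2]{Ber}, which holds over any real closed field by Tarski's principle. It states that a homogeneous polynomial map $\Phi:V\to V'$ of positive degree between finite-dimensional real vector spaces, with $V\neq0$, has a nontrivial zero if for each $t\ne0$ there are $v_0\ne0,v_1,\dots,v_p$ in $V$ with $D\Phi_t(v_i)=0$ for all $i$ and $\sum_iD^2\Phi_t(v_i,v_i)=0$. We apply it in the same way as in \cite{Ber}.

\begin{lemma}\label{real}
Let $k$ be real closed, and let $V_0,V,V_0',V'$ be finite-dimensional $F$-vector spaces. Let $\Phi:V\to V'$ be homogeneous of degree $d$, and let $\Psi:V\times V_0\to V_0'$ be bihomogeneous of degree $(d-1,1)$. Let $\alpha_i:V_0\to V$ and $\alpha_i':V_0'\to V'$ be linear maps, $0\le i\le p$, with $\alpha_0$ injective. Suppose that
\[D\Phi_t(\alpha_iv)=\alpha_i'\Psi(t,v),\qquad \textstyle\sum_iD^2\Phi_t(\alpha_iv,\alpha_iv)=0\]
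identically. If $\dim V_0>d\dim V_0'$, then $\Phi$ has a nontrivial zero.
\end{lemma}

\begin{proof}
After a choice of bases, the data form an $F$-point of a $k$-variety. By Greenberg's theorem we may therefore assume that they are defined over a subfield $k(\Gamma)\subset F$, where $\Gamma$ is a smooth projective curve. Let $D>0$ be a divisor on $\Gamma$ bounding the poles of all coefficients. For $t\in H^0((n+1)D)^{\dim V}$, the $k$-linear map
\[\Psi(t,\cdot):H^0(nD)^{\dim V_0}\to H^0((dn+d)D)^{\dim V_0'}\]
kills some $v\ne0$, once $n$ is large. Apply Beraldo's lemma to the restriction of $\Phi$ to $H^0((n+1)D)^{\dim V}$, with $v_i=\alpha_iv$.
\end{proof}

\begin{example}\label{nonreal}
If $k$ is real closed, the fraction field of $\ms O$ is nonreal, and $M>d^2\nu$, then $X(f)$ is linearly solvable. To see this, choose $a_0,\dots,a_p\in\ms O$ with $\sum a_i^2=0$ and $0\ne a_0\in k[w]$. First suppose that $\sigma(C)$ meets the open set $a_0\neq0$ of $\Aff^r$. Let $D$ be the pullback of the hyperplane at infinity, and put
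\[V(j)=\textstyle\bigoplus_iH^0(C,jD)\,e_i\ \subset\ \ms O\otimes_{k[w]}F(C).\]
Let $\Phi=f$ and $\Psi(t,v)=Df_t(v)$, and let $\alpha_i,\alpha_i'$ be multiplication by $a_i$. For suitable constants $b,b'$ independent of $j$ and of the test curve, these are maps between
\[V_0=V(j)^M,\quad V=V(j+b)^M,\quad V_0'=V(dj+b')^\nu,\quad V'=V(dj+b'+b)^\nu.\]
By (\ref{RR}), Lemma~\ref{real} applies for some $j$ independent of the test curve. This gives a nonzero solution in $H^0(C,\sigma^*\ms O(j+b))^{mM}$. An arbitrary test curve is a limit of test curves of the above kind with the same $C$ and the same $\sigma^*\ms O(1)$, so it has such a solution by Greenberg's theorem.
\end{example}

\section{Patching points on rationally connected varieties} \label{patching}

A {\em model} is a normal scheme $S$ with a projective birational morphism to $\Spec R$ that is not an isomorphism. Its reduced closed fiber $S_0$ is a connected curve. A closed point $P\in S_0$ is {\em ordinary} if both $S$ and $S_0$ are regular at $P$. We then write
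\[A_P=\widehat{\ms O}_{S,P}=k'[[\pi,z]],\qquad A_\wp=k'((z))[[\pi]],\]
where $\pi$ is an equation of $S_0$ and $\wp$ denotes the branch of $S_0$ at $P$. Let $\Sigma$ be a finite set of ordinary points that meets every component of $S_0$. Then $S_0\smallsetminus\Sigma$ is affine, and we let $A_\Sigma$ be the ring of formal functions along it. This is a two-dimensional normal Noetherian domain, complete for the $\mm$-adic topology. The fraction fields of the three rings are denoted by $K_P$, $K_\wp$ and $K_\Sigma$. All of them are large. The next lemma is of a standard kind in patching.

\begin{lemma}\label{intersection}
We have $K_\Sigma=K\otimes_RA_\Sigma$ and $K_P=K\otimes_RA_P$. An element of $K_\Sigma$ whose image in $K_\wp$ lies in $K_P$ for every $P\in\Sigma$ belongs to $K$.
\end{lemma}

\begin{proof}
Let $A$ be $A_\Sigma$ or $A_P$, and let $\mathfrak p$ be a nonzero prime of $A$ not containing $\mm$. Then $A/(\mathfrak p+\mm A)$ has finite length. By completeness $A/\mathfrak p$ is finite over $R$, and it has dimension one, so $\mathfrak p\cap R\ne0$. Hence $K\otimes_RA$ is a field.

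For the second assertion we may thus assume that the element lies in $A_\Sigma$ and in each $A_P$. Near $P$, its class modulo $\pi^n$ is a rational function on the curve $\pi^n=0$ that lies in the complete local ring at $P$, and so it is regular at $P$. The element is therefore a formal function along all of $S_0$, and it lies in $R$ by the theorem on formal functions.
\end{proof}

The following argument is Koll\'ar's (\cite{Kol99}, \cite{Kol04}).

\begin{lemma}\label{comb}
Let $Y$ be a smooth projective variety over a large field $L$ of characteristic zero, and let $L'=L(\zeta)$ be a finite extension, with $\zeta\ne0$. Suppose that $p\in Y(L)$ and $p'\in Y(L')$ are joined by a very free curve over $L'$. Then there is a very free curve $\gamma$ over $L$ with $\gamma(0)=p$ and $\gamma(\zeta)=p'$.
\end{lemma}

\begin{proof}
Blow up $\PP^1_{L[[\epsilon]]}$ at the point $\zeta$ of the closed fiber, and let $D$ be the strict transform of the horizontal divisor $\{0,\zeta\}$. The new closed fiber is $\PP^1_L\cup\PP^1_{L'}$. Map the first component to $p$. Map the second by the given curve, so that the node goes to $p$ and the point on $D$ goes to $p'$. The pullback of $T_Y$, twisted by $-D$, has no $H^1$. So the map extends over $L[[\epsilon]]$ with constant restriction to $D$, and it is very free on the generic fiber by semicontinuity. Now use that $L$ is large.
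\end{proof}

\begin{cor}\label{kollar}
Let $Y$ be a smooth projective rationally connected $K$-variety.
\begin{enumerate}[(a)]
\item Through each point of $Y(K_\Sigma)$ there are very free curves over $K_\Sigma$ whose tangent vectors at that point form a basis.
\item A point of $Y(K_\wp)$ that is joined to a point $p\in Y(K_P)$ by a very free curve over $K_\wp$ lies in the closure of $Y(K_P)$.
\end{enumerate}
\end{cor}

\begin{proof}
The scheme of very free curves starting at a given point is smooth, and its derivative map to the tangent space is smooth. In (a) this scheme has a rational point by Lemma~\ref{comb}, so its rational points are dense in some component. In (b), the implicit function theorem lets us approximate the given curve by one that starts at $p$ and is defined over a finite extension $K_P(\zeta)\subset K_\wp$. By Lemma~\ref{comb}, the endpoint of that curve is $\gamma(\zeta)$ for a curve $\gamma$ over $K_P$. Finally, $\zeta$ is a limit of elements of $K_P$.
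\end{proof}

In the next proof, the linear obstruction to patching is removed by allowing poles at some extra points and realizing them by rational curves. An analytic device of the same kind is used in \cite{DGX}.

\begin{prop}\label{patch}
Let $Y$ be a smooth projective rationally connected $K$-variety, and let $p\in Y(K_\Sigma)$. Suppose that for each $P\in\Sigma$, the image of $p$ in $Y(K_\wp)$ lies in the closure of $Y(K_P)$. Then $Y(K)\ne\varnothing$. Moreover, if $O\notin\Sigma$ is an ordinary point and $\mathfrak p$ is a height one prime of $A_O$, then $p$ is a $\mathfrak p$-adic limit of points of $Y(K)$.
\end{prop}

\begin{proof}
Let $n=\dim Y$. For each component $S_\alpha$ of $S_0$, choose distinct ordinary points $P_{\alpha1},\dots,P_{\alpha n}$ on it, outside $\Sigma\cup\{O\}$. Let $\Sigma'$ consist of $\Sigma$ and these points.

Let $U\subseteq Y$ be an affine neighborhood of $p$ with an \'etale map $\theta:U\to\Aff^n_K$. The scheme of $n$-tuples $(\gamma_1,\dots,\gamma_n)$ of very free curves with a common starting point in $U$ is smooth over $U$. By Corollary~\ref{kollar}(a), it has a $K_\Sigma$-point $\mu$ over $p$ for which the vectors $\xi_i=(\theta\gamma_i)'(0)$ form a basis. The field $K$ is dense in the product of its completions along the $S_\alpha$, and each of these contains $K_\Sigma$. So after a $K$-linear change of $\theta$, we may assume that $\xi_i$ is congruent modulo $xA_\wp^n$ to the standard basis vector $\mathbf e_i$, at every branch. Extend $\theta$ to \'etale coordinates $(\theta,\theta')$ on an affine neighborhood of $\mu$.

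For a point $p'$ of $U$, let $p'\oplus v$ be the formal deformation of $p'$ with $\theta(p'\oplus v)=\theta(p')+v$. If $X_1,X_2,\dots$ generate $K[U]$, its coordinates are the Taylor series $\sum_I(\partial^IX_j)(p')v^I/I!$. There are a nonzero $\delta_0\in R$ and an integer $b$ such that each $\delta_0^{|I|}\partial^IX_j$ is a polynomial over $R$ of degree at most $1+b|I|$ in the generators. Hence if $A$ is one of our complete domains and $h\in A$ is a common denominator of the $X_j(p')$, then $p'\oplus v$ converges $x$-adically in $h^{-1}A$ for $v\in x\delta_0h^bA^n$. Define $\mu\oplus v$ in the same way, keeping $\theta'$ fixed, and write $\gamma_i^v$ for its $i$-th curve. At each branch we have an identity of convergent germs
\begin{equation}\label{tooth}
\gamma_i^v(\phi)=p\oplus\bigl(v+\phi H_i(v,\phi)\bigr),\qquad H_i(0,0)=\xi_i.
\end{equation}

By Lemma~\ref{intersection}, $p$ and $\mu$ have denominators in $R$. So for a sufficiently divisible nonzero $\delta\in\mm$, the following hold. The series $p\oplus\delta v$ and $\mu\oplus\delta v$ converge for $v$ integral. At each branch of $\Sigma'$, the series $H_i(\delta v,\delta\phi)-\mathbf e_i$ has coefficients in $xA_\wp$ that tend to zero. Finally, (\ref{tooth}) and the rule $(p\oplus v)\oplus v'=p\oplus(v+v')$ are valid for arguments in $\delta A_\wp$.

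For $P\in\Sigma$, the hypothesis gives a point $p_P\in U(K_P)$ of the form $p\oplus\delta\epsilon_P$ with $\epsilon_P\in A_\wp^n$. A denominator for $p$, multiplied by an element of $A_P$ prime to $\pi$, is a denominator for $p_P$. So there is an $h_P\in A_P$ prime to $\pi$ such that $p_P\oplus\delta v\in U(K_P)$ for all $v\in h_PA_P^n$. For an integer $\ell$, consider the following equations in the modules $A_\wp^n$:
\begin{equation}\label{system}
\begin{aligned}
v-v_P&=\epsilon_P&&\text{for }P\in\Sigma,\\
v-v_P-\phi_PH_i(\delta v_P,\delta\phi_P)&=0&&\text{for }P=P_{\alpha i}.
\end{aligned}
\end{equation}
The unknowns are $v\in A_{\Sigma'}^n$; the vectors $v_P\in h_PA_P^n$ for $P\in\Sigma$; and $v_P\in A_P^n$, $\phi_P\in z^{-\ell}A_P$ for $P=P_{\alpha i}$.

Let $\ms L$ be the $R$-linear map obtained from the left sides by replacing $H_i$ with $\mathbf e_i$. Let $S_x$ be the projective curve defined by the part of $\operatorname{div}(x)$ supported on $S_0$. On $S_x$, let $\Gamma$ be the Cartier divisor given by the $h_P$ at the points of $\Sigma$, and let $\Gamma_i$ be the one given by $z$ at the points $P_{\alpha i}$. Modulo $x$, the cokernel of the $i$-th coordinate of $\ms L$ is $H^1(S_x,\ms O(\ell\Gamma_i-\Gamma))$. Since $\Gamma_i$ meets every component, it is ample, and this group vanishes for large $\ell$. Fix such an $\ell$. The difference between the left side of (\ref{system}) and $\ms L$ takes arguments that are congruent modulo $x^j$ to values that are congruent modulo $x^{j+1}$. So (\ref{system}) can be solved by successive approximation.

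Given a solution, take the point $p\oplus\delta v$ over $K_{\Sigma'}$, the points $p_P\oplus\delta v_P$ over $K_P$ for $P\in\Sigma$, and the points $\gamma_i^{\delta v_P}(\delta\phi_P)$ over $K_P$ for $P=P_{\alpha i}$. They agree in $U(K_\wp)$ at every branch, so they come from $U(K)$ by Lemma~\ref{intersection}. For the last assertion, take $\delta$ divisible by a high power of a nonzero element of $\mathfrak p\cap R$.
\end{proof}

\begin{thm}\label{lifting}
Let $S$ be a regular model, and let $\ms P\to S$ be a smooth quasi-projective morphism that has a section over $S_0$. If $\ms P_K$ admits a $K$-morphism to a smooth projective rationally connected variety $Y$, then $Y(K)\ne\varnothing$.
\end{thm}

\begin{proof}
Let $s$ be the section. Replacing $\ms P$ by $\ms P\times\Aff^1$, we may assume that the relative dimension is positive.

We first choose one point $P$ on each component $S_\alpha$ of $S_0$. Take an affine open $S'\subset S$ that meets $S_\alpha$ and no other component, and on which $S_0$ has an equation $\pi$. After shrinking $S'$, there are an open $\ms P'\subseteq\ms P$ containing $s(S_0\cap S')$ and an \'etale map $\theta:\ms P'\to\Aff^n_{S'}$ with $\theta s=0$. Consider the two maps to $Y$ from the generic fiber of $\ms P'\times_{S'}\ms P'$. At each generic point, their values are joined by a very free curve over a finite field extension. So there is a nonzero $g\in\ms O(S')[u_1,\dots,u_{2n}]$ such that the locus $g\ne0$ in $\ms P'\times_{S'}\ms P'$ has a finite \'etale cover $\ms C$, over whose generic fiber the two maps are joined by a family of very free curves.

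Write $g=\pi^mg_0$ with $g_0\not\equiv0\bmod\pi$. Order monomials by comparing first the exponents of $u_{2n}$, then those of $u_{2n-1}$, and so on. Let $u^I$ be the smallest monomial that occurs in $g_0\bmod\pi$. Choose an ordinary point $P\in S_\alpha\cap S'$ at which its coefficient is a unit. Let $\Sigma$ be the set of the chosen points.

Since $\ms P$ is smooth and $S_0\smallsetminus\Sigma$ is affine, $s$ lifts to an $A_\Sigma$-point of $\ms P$. By Proposition~\ref{patch}, it suffices to show for each $P\in\Sigma$ that its image in $Y(K_\wp)$ lies in the closure of $Y(K_P)$. Since $\theta$ is \'etale, there is a unique point $p(u)$ of $\ms P'$ over $A_P[[u_1,\dots,u_n]]$ that passes through $s(P)$ and satisfies $\theta(p(u))=u$. Over $A_\wp$, our point is $p(u^0)$ for some $u^0\in\pi A_\wp^n$.

Next we split the cover $\ms C$ on a monomial chart. Fix $D>\deg g$, and map $A_P[[u_1,\dots,u_{2n}]]$ to $k'[[z,\alpha_1,\dots,\alpha_{2n+1}]]$ by
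\begin{equation}\label{chart}
u_1=\alpha_1,\qquad u_{i+1}=u_i^D\alpha_{i+1},\qquad\pi=u_{2n}^D\alpha_{2n+1}.
\end{equation}
Then $\pi$, and every other monomial of $g_0\bmod\pi$, becomes $u^I$ times an element of $(\alpha_1,\dots,\alpha_{2n+1})$. So $g$ becomes a unit times a monomial in the $\alpha_i$. By Abhyankar's lemma, there are a finite extension $k''/k'$ and an integer $b\geq 1$ such that the pullback of $\ms C$ has a section over
\[k''[[z,\alpha_1^{1/b},\dots,\alpha_{2n+1}^{1/b}]][(\alpha_1\cdots\alpha_{2n+1})^{-1}].\]
Choose a generator $\eta_0\ne0$ of $k''/k'$ that is a $b$-th power in $k''$, and let $\Phi$ be its minimal polynomial. Put $a_i=b(D+1)^{i-1}$ for $1\le i\le2n$.

Now let $N$ be a positive multiple of $b$. Choose $\ell\ge0$ and $\tilde u\in\pi z^{-\ell}A_P^n$ with $\tilde u\equiv u^0\bmod\pi^N$, and then a multiple $e$ of $b$ with $e>\ell+Da_{2n}$. The blow-up of $\Spec A_P$ in $(z^e,\pi)$ is a model of $A_P$, whose closed fiber is $\PP^1_{k'}$ with coordinate $\eta=z^e/\pi$. Let $P'$ be the ordinary point $\Phi(\eta)=0$ on it, with branch $\wp'$, and let $A'$ be the ring of formal functions along the complement of $P'$. The function $\psi=\Phi(0)/\Phi(\eta)$ equals $1$ at $\eta=0$ and vanishes at $\eta=\infty$. Both $\psi$ and $(1-\psi^N)/\eta$ lie in $A'$, so $(1-\psi^N)\tilde u_i\in z^{e-\ell}A'$. Define elements of $zA'$ by
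\[u_i'=(1-\psi^N)\tilde u_i+z^{a_i}\psi^N,\qquad u'_{n+i}=z^{a_{n+i}}\qquad(1\le i\le n).\]
They give points $p'=p(u_1',\dots,u_n')$ over $A'$ and $p''=p(u'_{n+1},\dots,u'_{2n})$ over $A_P$.

In $A_{\wp'}=k''((\eta-\eta_0))[[z]]$, each $u_i'$ is a $b$-th power of valuation $a_i$, and $\pi=z^e/\eta$ is a $b$-th power of valuation $e$. So the values of the $\alpha_i$ determined by (\ref{chart}) are $b$-th powers in the maximal ideal, and $(p',p'')$ lifts to a $K_{\wp'}$-point of $\ms C$. The images of $p'$ and $p''$ in $Y$ are therefore joined by a very free curve over $K_{\wp'}$. By Corollary~\ref{kollar}(b), Proposition~\ref{patch} applies to the image of $p'$, with $A_P$ in place of $R$.

In that proposition, take $O$ to be the point $\eta=\infty$, whose complete local ring is $k'[[z,\eta^{-1}]]$, and take $\mathfrak p=(\eta^{-1})$. The $\mathfrak p$-adic completion is the original field $K_\wp$. So the image of $p'$ in $Y(K_\wp)$ lies in the closure of $Y(K_P)$. Since $\psi\in\pi A_\wp$, we have $u_i'\equiv u_i^0\bmod\pi^N$ for $i\le n$. Letting $N$ grow completes the proof.
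\end{proof}

\section{Rationally connected subfamilies} \label{subfamilies}

In this section $X\to W$ is linearly solvable. Call a valued field $E\supseteq k$ {\em $F$-like} if it is elementarily equivalent to $F$ with constants from $k$. Finitely many such fields embed elementarily in a common one. The Ax--Kochen--Ershov theorem \cite[\S4.6]{PD} says that an extension of henselian valued fields of residue characteristic zero is elementary if the extensions of residue fields and of value groups are. In particular, if $E$ is $F$-like, then the Puiseux field $\Omega=\bigcup_nE((\epsilon^{1/n}))$, with the composite valuation, is an elementary extension of $E$.

A {\em family} is a closed subset $Z\subseteq Q\times X$, where $Q$ is a projective $k$-scheme. A lift {\em lies in} the family if its image is contained in a geometric fiber $Z_q$. The family is {\em solvable} if, for some $\lambda$, every test curve over $F$ has a lift of ratio at most $\lambda$ that lies in it. Test curves and lifts of bounded degree are parametrized by $k$-schemes of finite type. So it makes no difference if $F$ is replaced here by another $F$-like field.

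A lift has {\em type} $(s,c)$ if its image is contained in a closed subset of dimension at most $s$ that is defined over a field of transcendence degree at most $c$ over $k$. Taking closures in the Hilbert scheme shows that this holds if and only if it lies in a family with $\dim Q\le c$ and all $\dim Z_q\le s$. The type is {\em admissible} if, for some $\lambda$, every test curve over every $F$-like field has a lift of that type and of ratio at most $\lambda$.

A test curve is {\em $\Lambda$-bad} for a family (resp.\ a type) if it has no lift of ratio at most $\Lambda$ lying in that family (resp.\ of that type). Such curves exist for every $\Lambda$ if the family is not solvable (resp.\ the type is not admissible), and they remain bad in elementary extensions.

\subsection{Lifting several curves at once}
A {\em block} over $E$ is a connected projective nodal $E$-curve $C$ with a morphism $\sigma:C\to W_E$ that contracts no component, such that $H^1(C,\sigma^*\ms O(1))=0$ and $C$ has a smooth closed point of degree at most $\deg\sigma$. For example, a test curve over a finite extension of $E$ is a block over $E$.

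\begin{lemma}\label{amalgam}
Let $(C_j,\sigma_j)$ be finitely many blocks over an $F$-like field $E$, and let $\omega_j$ be positive rational weights with $\sum\omega_j\le1$. There is a test curve $(C,\sigma)$ over $\Omega$ with the following property. If $T\to W$ is projective, and $t$ is a lift of $\sigma$ to $T$ of ratio at most $\lambda$, then the normalization of each $C_j$ has a lift $t_j$ over $E$ of degree at most $3\lambda\omega_j^{-1}\deg\sigma_j$, such that:
\begin{enumerate}[(a)]
\item at each geometric node of $C_j$, the two values of $t_j$ are equal or are connected by a chain of rational curves in a fiber of $T\to W$;
\item if $Z\subseteq Q\times T$ is a family, and $t$ lies in $Z_q$ with $q\in Q(\bar\Omega)$, then all the $t_j$ and these chains lie in the fiber over the specialization $\bar q\in Q(\bar E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $n_j$ copies of $C_j$, where $n_j\deg\sigma_j=\omega_jN$ for a suitable integer $N$, and fix an $E$-line in $W$. On each copy choose a smooth closed point of degree at most $\deg\sigma_j$. Connect it, by a line over its residue field, to a closed point of the fixed line with the same residue field, using different points for different copies. The result is a geometrically connected nodal curve with a map to $W$ of degree at most $3N$. The pullback of $\ms O(1)$ has no $H^1$, because each connecting line carries only two nodes.

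Smooth this curve over $E[[\epsilon]]$. The line bundle and its sections extend, and so does a smooth $E$-point of the fixed line. Let $(C,\sigma)$ be the generic fiber, viewed over $\Omega$.

The lift $t$ is defined over some $E((\epsilon^{1/n}))$. After base change to $E[[\epsilon^{1/n}]]$, the total space has at worst singularities of type $A$. Resolve them, and blow up closed points until $t$ becomes a morphism. Each geometric fiber of this modification is a point or a connected union of rational curves. Restricting $t$ to the closed fiber gives lifts of all the copies, satisfying (a) and (b), of total degree at most $3\lambda N$. For each $j$, keep a copy on which the degree is smallest.
\end{proof}

We refer to this construction as {\em amalgamation}; the weights are equal unless we say otherwise. Amalgamating bad curves shows that if a finite union of families is solvable, then so is one of them.

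\subsection{A minimal family}
The type $(\dim X,0)$ is admissible. Let $s$ be the least integer for which some type $(s,c)$ is admissible.

\begin{prop}\label{bounded}
There is a solvable family whose fibers have dimension at most $s$.
\end{prop}

\begin{proof}
Let $c$ be minimal such that $(s,c)$ is admissible, say with constant $\lambda$. Choose test curves $\tau_1$ and $\tau_2$ that are $9\lambda$-bad for the types $(s-1,c+s)$ and $(s,c-1)$, over a common $F$-like field $E$. (If $c=0$, then $\tau_2$ is arbitrary.) Amalgamate them with an arbitrary test curve $\tau$ over $E$.

The resulting curve has a lift of ratio at most $\lambda$ inside an integral subvariety $Z_q\subseteq X_{\bar\Omega}$ of dimension at most $s$, whose Hilbert point $q$ satisfies $\td_kk(q)\le c$. So $Z_{\bar q}$ contains lifts $t,t_1,t_2$ of $\tau,\tau_1,\tau_2$ of ratio at most $9\lambda$. By the choice of $\tau_2$ we have $\td_kk(\bar q)=c$. Hence $q$ and $\bar q$ lie over the same point of the Hilbert scheme, and $Z_{\bar q}$ is geometrically integral.

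Let $P,P'$ be independent generic points, over $\bar E$, of the source of $\tau_1$. Since $t_1$ is not of type $(s-1,c+s)$, the variety $Z_{\bar q}$ has dimension $s$, the point $z=t_1(P)$ is generic on it over $k(\bar q)$, and $t_1(P')$ is generic on it over $k(\bar q,z)$.

We now use the usual multiplicity argument (cf.\ \cite[V.2.9]{Kol96}). Let $e$ be an integer with $e\ge9\lambda\deg\tau_1$. A form of degree $j$ over $k(\bar q,z)$ that vanishes on $Z_{\bar q}$ to order greater than $je$ at the smooth point $z$ must vanish along $t_1$. So it vanishes at $t_1(P')$, and hence on $Z_{\bar q}$. The Hilbert function of $Z_{\bar q}$ is thus at most $\binom{je+s}{s}$, and $\deg Z_{\bar q}\le e^s$. This bound does not depend on $\tau$. The geometrically integral $s$-dimensional subvarieties of degree at most $e^s$ lie in finitely many components of the Hilbert scheme, and these give the desired family.
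\end{proof}

Among the families provided by Proposition~\ref{bounded}, choose one with $\dim Q$ minimal. We may assume that $Z$ is irreducible and maps onto $Q$. The geometric components of the generic fiber define a point of the Hilbert scheme of $X$; let $Q'$ be its closure. Then $\dim Q'\le\dim Q$, and over a dense open subset of $Q$ every component of a geometric fiber is a member of $Q'$. The family over the complement of that open set is not solvable. Hence the family over $Q'$ is, and we replace $Q$ by $Q'$.

\begin{notation}\label{notn}
From now on, $Q$ is an integral closed subscheme of the Hilbert scheme of $X$, of dimension $c$, with universal family $Z\subseteq Q\times X$. The generic fiber is geometrically integral of dimension $s$. The family is solvable, but its restriction to a proper closed subset of $Q$ is not. By a {\em modification} we mean a birational morphism $T\to Z$ from a projective variety, embedded so that the degree of a curve in $T$ is at least its degree in $X$. A lift to $T$ is {\em horizontal} if its composite with $T\to Q$ is constant.
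\end{notation}

\begin{lemma}\label{horizontal}
For each modification $T$, there is a $\lambda$ such that every test curve over an $F$-like field has a horizontal lift to $T$ of ratio at most $\lambda$.
\end{lemma}

\begin{proof}
The rational map $Z\dashrightarrow T$ is given by forms of some fixed degree, with common zero locus $Z'\ne Z$. Let $Q^\circ\subseteq Q$ be a dense open set over which the fibers of $Z$ are geometrically integral and not contained in $Z'$. Let $\lambda_0$ be a solvability constant for $Z$. Amalgamate a given test curve with curves that are $9\lambda_0$-bad for the family over $Q\smallsetminus Q^\circ$ and for the type $(s-1,2c)$. Take a lift $t$ over $\Omega$, of ratio at most $\lambda_0$, that lies in $Z$.

By Lemma~\ref{amalgam}(b), $t$ is not of type $(s-1,2c)$, and every $q$ for which $t$ lies in $Z_q$ belongs to $Q^\circ$. Two distinct fibers over $Q^\circ$ meet in dimension less than $s$. So $q$ is unique, and hence it is $\Omega$-rational. For the same reason $t$ does not lie in $Z'_q$. Thus $(q,t)$ gives a horizontal lift to $T$, whose ratio is bounded in terms of $\lambda_0$ and $T$. Apply Lemma~\ref{amalgam} to this lift and to the graph of $T\to Q$. This gives the assertion over an elementary extension of the given field, which suffices.
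\end{proof}

\begin{prop}\label{RC}
If $T$ is a smooth modification, then $T\to W\times Q$ is dominant, and its generic fiber is geometrically integral and rationally connected.
\end{prop}

\begin{proof}
Let $T\to B_0\to W\times Q$ be the Stein factorization. Let $m$ be the degree of the second map, with $m=0$ if it is not dominant. For $q$ in a dense open set $Q^\circ$, the fiber $B_{0,q}$ is geometrically integral and of degree $m$ over $W$. Over a suitable $F$-like field, take $c+1$ lines that are independent and generic over $k$. Amalgamate them with a sufficiently bad curve for $Q\smallsetminus Q^\circ$. By Lemma~\ref{horizontal}, all the lines lift to a single $T_q$ with $q\in Q^\circ$. One of them is still generic over $k(q)$. Its preimage in $B_{0,q}$ has a section, and is geometrically irreducible by Bertini's theorem. So $m=1$.

It remains to prove rational connectedness, and for this we may change $T$. So we can factor the map as $T\to B\to W\times Q$, where $B$ is smooth and projective, and its generic fiber is the maximal rationally connected quotient of that of $T$. This quotient is not uniruled \cite[Corollary~1.4]{GHS}. Suppose that it has positive dimension. Uniruledness is constant in smooth proper families \cite[IV.1.10]{Kol96}. So after shrinking $Q^\circ$, for all $q\in Q^\circ$ the varieties $T_q$ and $B_q$ are geometrically integral, $s=\dim T_q\ge\dim B_q>r$, and the generic fiber of $B_q\to W$ is not uniruled. Let $k_1$ be the algebraic closure of $k(q)$, and call a point of $B_q$ {\em generic} if it is generic over $k_1$. No rational curve in a fiber of $B_q\to W$ passes through a generic point. We deduce:
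\begin{itemize}
\item[$(*)$] If a test curve is defined over $k_2\supseteq k_1$, then any lift $\beta$ of it to $B_q$ that passes through a generic point is defined over an extension of $k_2$ of transcendence degree at most $s$.
\end{itemize}
Indeed, let $P$ be a point of the curve that is generic over a field of definition of $\beta$. Then $\beta(P)$ is generic. If $\beta$ moved among the lifts with this value at $P$, bend and break \cite[II.5]{Kol96} would give a rational curve through $\beta(P)$ in its fiber over $W$. So $\beta$ is algebraic over $k_2(P,\beta(P))$, and $(*)$ follows because $P$ is independent of $\beta$.

Let $\lambda$ be as in Lemma~\ref{horizontal}, and put $J=(r+1)(c+s)+s+1$. Choose a test curve $(C_1,\sigma_1)$, over an $F$-like field $E$, that is $6\lambda(1+J)$-bad for the type $(s-1,c+Js)$. Since $C_1(E)$ is infinite, over some elementary extension $E'$ there are points $P_1,\dots,P_J\in C_1(E')$ that are independent and generic over $E$. By interpolation, there is a polynomial map $\sigma_2:\PP^1\to W$ of degree $J$ with $\sigma_2(j)=\sigma_1(P_j)$ for $1\le j\le J$, defined over the field generated by these values. That field has transcendence degree at most $rJ$ over $k$. Gluing each $P_j\in C_1$ to $j\in\PP^1$ gives a block. Amalgamate it with a $6\lambda$-bad curve for $Q\smallsetminus Q^\circ$. We obtain $q\in Q^\circ$ and lifts $t_1,t_2$ of $\sigma_1,\sigma_2$ to $T_q$, where $t_1$ has ratio at most $6\lambda(1+J)$. Let $\beta_1,\beta_2$ be their images in $B_q$.

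The curve $\beta_1$ passes through a generic point, since otherwise $t_1$ would have type $(s-1,c)$. By $(*)$, $\beta_1$ is defined over a field $E_1\supseteq Ek_1$ of transcendence degree at most $c+s$ over $E$. After renumbering, $P_1,\dots,P_{J'}$ are independent and generic over $E_1$, where $J'=J-c-s$. For $j\le J'$ the point $\beta_1(P_j)$ is generic, so it equals $\beta_2(j)$ by Lemma~\ref{amalgam}. Applying $(*)$ to $\beta_2$ gives
\[\td_{k_1}k_1\bigl(\beta_1(P_1),\dots,\beta_1(P_{J'})\bigr)\le rJ+s<(r+1)J'.\]
Hence for some $j\le J'$, the point $\beta_1(P_j)$ has transcendence degree at most $r$ over the field $k_2=k_1(\beta_1(P_1),\dots,\beta_1(P_{j-1}))$. As $P_j$ is generic over $E_1k_2$, all of $\beta_1$ lies in a $k_2$-subvariety of $B_q$ of dimension at most $r$. Its preimage is a proper closed subset of $T_q$. So $t_1$ has type $(s-1,c+Js)$, which is a contradiction.
\end{proof}

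So far, the parameter $q$ of a horizontal lift over $F$ is an arbitrary $F$-point of $Q$. We now make it constant and generic.

\begin{prop}\label{constant}
Suppose that $k$ is countable. Let $T$ be a modification, and let $\sigma$ be a test curve over $F$. Then there are an ultrapower $k^*$ of $k$, a point $q\in Q(k^*)$ lying over the generic point of $Q$, and a lift of $\sigma$ to $T_q$ over $k^*((x))$.
\end{prop}

\begin{proof}
Let $\lambda$ be as in Lemma~\ref{horizontal}. List the proper closed subsets of $Q$ as $Q_1,Q_2,\dots$, and let $\tau_j$ be a test curve over $F$ that is $3\lambda2^{j+1}$-bad for the family over $Q_j$. The subfield $F_n=k((x^n))$ of $F$ is $F$-like. View $\sigma,\tau_1,\dots,\tau_n$ as blocks over $F_n$, and amalgamate them with weights $2^{-1},2^{-2},\dots,2^{-n-1}$. This gives a point $q_n\in Q(F_n)$ and lifts of these curves to $T_{q_n}$ over $F$. Ratios are the same over $F_n$ and over $F$. So they are at most $6\lambda$ for $\sigma$, and at most $3\lambda2^{j+1}$ for $\tau_j$.

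Take ultrapowers along a nonprincipal ultrafilter on the indices $n$. The valuation ring $k[[x]]^*[1/x]$ of $F^*$ has residue field $k^*((x))$, the residue map being given coefficientwise. Since $q_n$ is congruent modulo $x^n$ to a $k$-point, $(q_n)$ specializes to a point $q\in Q(k^*)$. The lifts specialize to lifts of $\sigma$ and of all the $\tau_j$ to $T_q$, and their degrees do not increase. As $k^*((x))$ is an elementary extension of $F$, the curve $\tau_j$ is still bad over it. So $q\notin Q_j$ for every $j$.
\end{proof}

\section{Points over two-dimensional henselian fields} \label{results}

\subsection{The transfer principle}

\begin{thm}\label{transfer}
Let $k$ be a field of characteristic zero, and let $X\to W$ be linearly solvable. Let $X'\subseteq X$ be a closed subset, possibly empty, such that some test curve over $F$ has no lift to $X'$. If the entries of $\sigma\in R^r$ are algebraically independent over $k$, then $X\smallsetminus X'$ has a $K$-point lying over $\sigma\in W(K)$.
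\end{thm}

\begin{proof}
We may replace $k$ by a countable elementary subfield over which $X$, $X'$ and $\sigma$ are defined, since the hypotheses descend by the Ax--Kochen--Ershov theorem. We use Notation~\ref{notn}.

By weak toroidalization \cite[Theorem~1.1]{ADK}, there are smooth projective birational models $T\to Z$ and $B\to W\times Q$, with strict normal crossings divisors $\sum D_i$ and $\sum\Delta_j$, such that the induced map $\rho:T\to B$ is a toroidal morphism. Thus $\rho^*\Delta_j=\sum_im_{ij}D_i$, and $\rho^*\Omega_B(\log\Delta)$ is a subbundle of $\Omega_T(\log D)$. By Lemma~\ref{horizontal}, $T$ does not map into $X'$. So by Proposition~\ref{RC} there is a dense open set $V$, common to $W\times Q$ and $B\smallsetminus\Delta$, over which the fibers of $\rho$ are smooth and rationally connected and do not map into $X'$.

Cover $B$ by finitely many affine charts on which the $\Delta_j$ are principal. List generators of their coordinate rings and equations of the $\Delta_j$. Choose pairwise nonassociate irreducible polynomials $G_1,\dots,G_m\in k(Q)[w]$ such that every nonzero function on the list is a product of powers of the $G_j$ and an element of $k(Q)^\times$, and such that the locus $\prod G_j\ne0$ in $\Aff^r_{k(Q)}$ lies in $V$.

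We first choose a polynomial approximation to $\sigma$. Let $\partial_1,\dots,\partial_c$ be the partial derivatives with respect to a transcendence basis of $k(Q)/k$. Consider the $m\times(c+m)$ matrix
\[\mathsf M=\bigl(\,(\partial_iG_j)(\sigma)\ \big|\ {-\operatorname{diag}}\,G_j(\sigma)\,\bigr)\]
over $R\otimes_kk(Q)$. Since $K$ is a separable extension of $k(\sigma)\cong k(w)$, the product $\prod G_j(\sigma)$ defines a reduced divisor in the regular ring $K\otimes_kk(Q)$. Hence $\mathsf M$ has rank $m$ at every prime of height at most one of that ring. Put $R_1=k(Q)[[x,y]]$. The ring $K\otimes_RR_1$ has dimension at most one and is flat over $K\otimes_kk(Q)$, so $\mathsf M$ is surjective over it. Thus
\[\mathsf M\mathsf M'=\delta\cdot\mathrm{Id}\]
for a matrix $\mathsf M'$ over $R_1$ and a nonzero $\delta\in\mm\subset R$. We may assume that the order of $\delta$ exceeds that of each $G_j(\sigma)$. After a linear change of $x,y$, we may also assume that $x\nmid\delta$. By Weierstrass division, there is then a nonconstant $\sigma'\in k[[x]][y]^r$ with $\sigma'\equiv\sigma\bmod\delta^3$.

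Apply Proposition~\ref{constant} to the test curve $\sigma':\PP^1_F\to W_F$. Put $R^*=k^*[[x,y]]$ and $K^*=k^*((x,y))$. We get an embedding $q:k(Q)\to k^*$ and a point $t\in T(K^*)$ over $b'=(\sigma',q)$. No $G_j$ vanishes at $b'$, so $b'\in V(K^*)$.

Next we move $b'$ to a point over $\sigma$ without changing the divisors of the $G_j$. For $v\in(\mm R^*)^c$, define a homomorphism $q_v:k(Q)\to R^*$ by $q_v(h)=\sum_Iq(\partial^Ih)v^I/I!$. Consider the equations
\[(1-u_j)\,G_j(\sigma,q_v)-G_j(\sigma',q)=0\qquad(1\le j\le m).\]
At $(v,u)=0$ the left sides are divisible by $\delta^3$, and their Jacobian matrix is $\mathsf M$. After substituting $(v,u)=\delta\mathsf M'\zeta$ and dividing by $\delta^2$, the constant terms lie in $\delta R^*$ and the linear part is $\zeta$. So Hensel's lemma gives a solution with entries in $\mm R^*$. Put $b=(\sigma,q_v)\in V(K^*)$. Every function $g$ on our list then satisfies
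\begin{equation}\label{close}
g(b)\in g(b')\,(1+\mm R^*).
\end{equation}
Let $S$ be a regular model of $R^*$ on which $t$, and hence $b'$, is a morphism. By (\ref{close}), $b$ is also a morphism $S\to B$, it agrees with $b'$ on $S_0$, and $b^*\Delta_j=b'^*\Delta_j$. Moreover, the ratio of the two pullbacks of a local equation of $\Delta_j$ equals $1$ on $S_0$.

Let $\ms T\to S\times T$ be the scheme of isomorphisms $\phi_i:t^*\ms O(D_i)\to\ms O(D_i)$ that carry canonical sections to canonical sections. Locally on $T$, the equations $a_i$ of the $D_i$ through a point are part of a system of \'etale coordinates, and $\ms T$ is given by $a_i=\phi_i\,a_i(t)$ with $\phi_i$ invertible. So $\ms T$ is smooth over $S$, and its relative cotangent bundle is the pullback of $\Omega_T(\log D)$. Define $\ms B\to S\times B$ in the same way, using $b'$ and the $\Delta_j$. The map $\ms T\to\ms B$ given by $\rho$ and the products $\bigotimes_i\phi_i^{m_{ij}}$ is smooth, since it is injective on cotangent spaces relative to $S$.

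The morphism $b$ defines a section of $\ms B$, which agrees over $S_0$ with the tautological section defined by $b'$. Let $\ms P\subseteq\ms T$ be the preimage of the section $b$. Then $\ms P$ is smooth and quasi-projective over $S$, and $t$ gives a section of it over $S_0$. Its generic fiber maps to $Y=\rho^{-1}(b)$. By Theorem~\ref{lifting}, $Y(K^*)$ is nonempty, and it is Zariski dense because $K^*$ is large. So $X\smallsetminus X'$ has a $K^*$-point over $\sigma$.

Finally, write this point with homogeneous coordinates in $R^*$. Some form vanishing on $X'$ takes a value there that is nonzero modulo $\mm^n$, for some $n$. Since $k^*$ is an elementary extension of $k$, for every $N$ the equations of the fiber $X_\sigma$ have a solution over $R$ modulo $\mm^N$ at which the same form is nonzero modulo $\mm^n$. By the strong approximation theorem \cite{PP}, for large $N$ every solution modulo $\mm^N$ is congruent modulo $\mm^n$ to an exact solution over $R$. This gives the required point.
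\end{proof}

\subsection{Zeros of forms}

\begin{thm}\label{main}
Let $k$ be a field of characteristic zero, and let $L$ be a finite extension of $k((x,y))$.
\begin{enumerate}[(a)]
\item If $k$ satisfies $C(d,a)$, then $L$ satisfies $C(d,ad^2)$. In particular, if $k$ is $C_i$, then $L$ is $C_{i+2}$.
\item If $k$ is real closed and $L$ is nonreal, then $L$ is $C_2$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $f$ be a system of $\nu$ forms of degree $d$ over $L$ in $M$ variables, where $M>ad^2\nu$ in case (a) and $M>d^2\nu$ in case (b). Its coefficients lie in a subfield $\kappa\subseteq L$ that is finite over $k(\sigma)$, for some $\sigma\in R^r$ with $r\ge2$ algebraically independent entries. In case (b) we take $\kappa$ to be nonreal. Identify $k[\sigma]$ with $k[w]$, and let $\ms O\subset\kappa$ be generated over $k[w]$ by an integral primitive element. After scaling, $f$ has coefficients in $\ms O$. By Example~\ref{tsen} or Example~\ref{nonreal}, $X=X(f)$ is linearly solvable.

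Let $X'\subseteq X$ consist of the points over the hyperplane at infinity, together with the points $p$ over $\Aff^r$ at which $T_1,\dots,T_M$ do not generate the unit ideal of $\ms O\otimes_{k[w]}k(p)$. This set is closed, because $\ms O$ is finite over $k[w]$. Let $\ell\subset W$ be a general line over $k$. Since $k$ is algebraically closed in $F$, Bertini's theorem shows that $\ms O\otimes_{k[w]}F(\ell)$ is a field. So $\ell$ has no lift to $X'$ over $F$.

Theorem~\ref{transfer} now gives a zero of $f$ in $(\ms O\otimes_{k[w]}K)^M$ whose entries generate the unit ideal. Its image in $L^M$ is a nontrivial zero.
\end{proof}

\begin{cor}\label{henselian}
Let $A$ be an excellent henselian local domain of dimension two, with fraction field $L$ and with residue field $k$ of characteristic zero.
\begin{enumerate}[(a)]
\item If $k$ is $C_i$, then $L$ is $C_{i+2}$.
\item If $k$ is real closed, then every form over $L$ of odd degree $d$ in more than $d^2$ variables has a nontrivial zero. If moreover $L$ is nonreal, then $L$ is $C_2$.
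\end{enumerate}
\end{cor}

\begin{proof}
The normalization $A'$ of $A$ is an excellent henselian local domain, with residue field finite over $k$. Its completion is a domain that is finite over $k[[x,y]]$, by Cohen's structure theorem. Theorem~\ref{main} gives a nontrivial zero with entries in this completion. By Popescu's approximation theorem \cite{Pps}, solutions of polynomial equations over the completion are limits of solutions over $A'$, and a close enough approximation is nontrivial.
\end{proof}

\begin{rem}
The factor $d^2$ in Theorem~\ref{main}(a) cannot be lowered. If $f$ is a form of degree $d$ without nontrivial zeros over $k$, then $\sum_{0\le i,j<d}x^iy^jf(T^{(i,j)})$, in $d^2$ disjoint sets of variables, has none over $k((x))((y))$.
\end{rem}

\begin{rem}
The argument does not cover residue characteristic $p$, since it relies on toroidalization, on Abhyankar's lemma and on the Ax--Kochen--Ershov theorem. Nor does it cover power series in three or more variables: the proof of Proposition~\ref{patch} uses that $S_0$ is a curve, so that the extra poles can be placed along disjoint divisors.
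\end{rem}

\end{document}
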